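\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{OldTheorem}{Theorem}
\renewcommand{\theOldTheorem}{\Alph{OldTheorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fs}{\mathfrak s}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ad}{Ad}

\title[Divergence of polyhedral Fourier sums]{On the divergence of polyhedral Fourier sums on compact Lie groups}
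\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{43A50, 43A75, 42B08, 22E30}
\keywords{Carleson's theorem, compact Lie groups, polyhedral partial sums, Weyl multipliers, sub-Laplacians}

\begin{document}

\begin{abstract}
We show that the Carleson--Fefferman theorem on polyhedral partial sums fails on every non-abelian compact connected Lie group of rank at least two. Whenever the summation polytope has a vertex on a wall of a Weyl chamber, some continuous function has almost everywhere unbounded partial sums. The cubic sums on $U(2)$ are the simplest case. We obtain the same divergence for the spectral sums of a sub-Laplacian on a two-step nilpotent group, and for those of constant coefficient elliptic systems with a conical point. All three results come from transplanting double trigonometric polynomials whose spectra are ordered by a family of parabolas.
\end{abstract}

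\maketitle

\section{Introduction}

Let $G$ be a compact connected Lie group with normalized Haar measure. Fix an $\Ad$-invariant inner product on its Lie algebra $\fg$, and let $\ft$ be the Lie algebra of a maximal torus. We regard weights and roots as vectors of $\ft$, so that $\exp H$ acts on a vector of weight $\mu$ by $e^{i\langle\mu,H\rangle}$. A \emph{wall} is a hyperplane of $\ft$ orthogonal to a root. Let $\Lambda^+$ be the set of highest weights of the irreducible representations $\pi_\lambda$ of $G$. The Fourier series of $f\in L^2(G)$ is $\sum_{\lambda\in\Lambda^+}f_\lambda$, where $f_\lambda$ is the orthogonal projection of $f$ on the span of the matrix coefficients of $\pi_\lambda$.

\begin{definition}
A convex polytope $P\subset\ft$ is \emph{admissible} if it is invariant under the Weyl group and contains the origin in its interior. The corresponding \emph{polyhedral partial sums} are
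\[
S_Nf=\sum_{\lambda\in\Lambda^+\cap NP}f_\lambda,\qquad N=1,2,\ldots.
\]
\end{definition}

\begin{definition}
A positive non-decreasing function $w$ on $[0,\infty)$ is a \emph{Weyl multiplier} for the pair $(G,P)$ if $S_Nf$ converges a.e.\ whenever
\begin{equation}\label{weyl}
\sum_{\lambda\in\Lambda^+}w(|\lambda|)\|f_\lambda\|_2^2<\infty.
\end{equation}
\end{definition}

On abelian groups no growing multiplier is needed.

\begin{OldTheorem}[Carleson \cite{Car}, Fefferman \cite{Fef}; see also \cite{Sjo}]\label{A}
If $G$ is a torus, then $S_Nf\to f$ a.e.\ for every admissible $P$ and every $f\in L^2(G)$.
\end{OldTheorem}

Stanton and Tomas took up the non-abelian case in the 1970s. Their results include the following; see \cite{CGTV} for later work on pointwise convergence.

\begin{OldTheorem}[Stanton--Tomas \cite{ST1,ST2}]\label{B}
Let $G$ be simple and simply connected. The polyhedral partial sums of every central function in $L^2(G)$ converge a.e. For $p<2$, a.e.\ convergence fails for some function in $L^p(G)$.
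\end{OldTheorem}

This leaves the case of general functions in $L^p(G)$, $p\ge2$, which as far as we know has remained open:

\smallskip
1) \emph{Does Theorem \ref{A} hold on non-abelian compact connected Lie groups?}
\smallskip

The general theory of orthogonal series shows that $\log^2(2+t)$ is always a Weyl multiplier. This rests on the next inequality, which we will also use.

\begin{OldTheorem}[Menshov--Rademacher, see \cite{KaSa}]\label{MR}
If $h_1,\ldots,h_n$ are pairwise orthogonal scalar or vector-valued functions on a measure space, then
\[
\Big\|\max_{m\le n}\Big|\sum_{j\le m}h_j\Big|\Big\|_2\le(2+\log_2n)\Big\|\sum_{j\le n}h_j\Big\|_2 .
\]
\end{OldTheorem}

The same logarithm appears for spectral sums on arbitrary Lie groups.

\begin{OldTheorem}[Meaney--M\"uller--Prestini \cite{MMP}; see also \cite{CDY}]\label{MMP}
Let $L$ be an invariant sub-Laplacian on a connected Lie group. If $\log(2+L)f\in L^2$, then $\one_{[0,R]}(L)f\to f$ a.e.\ as $R\to\infty$.
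\end{OldTheorem}

This raises a second question:

\smallskip
2) \emph{Is the condition $f\in L^2$ sufficient in Theorem \ref{MMP}?}
\smallskip

Counterexamples to a.e.\ convergence of Laplace eigenfunction expansions on closed manifolds were found very recently \cite{X1,X2}. The metrics there are assembled from infinitely many perturbations. No such freedom exists in questions 1) and 2), where the operators commute with all translations.

We answer both questions in the negative. Below, $a\lesssim b$ means $a\le Cb$ with a constant $C$ that depends only on the fixed data (the group, the polytope or the operator), and $a\sim b$ means that $a\lesssim b$ and $b\lesssim a$. The measure of a set $E$ is written $|E|$. The main theorem is a lower bound for the maximal partial sum.

\begin{theorem}\label{T1}
Suppose that an admissible polytope $P$ has a vertex on a wall. There is $c>0$ such that for every large $N$ some $f\in C^\infty(G)$ with $\|f\|_2\le1$ satisfies
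\[
\Big|\Big\{g\in G:\ \max_{m\le N}|S_mf(g)|\ge c(\log N)^{1/4}\Big\}\Big|\ge c.
\]
\end{theorem}

The construction behind this theorem gives the following.

\begin{corollary}\label{C1}
Let $P$ be as in Theorem \ref{T1}. No positive non-decreasing function $w(t)=o(\sqrt{\log t})$ is a Weyl multiplier for $(G,P)$. In fact, for each such $w$ there is a continuous function $f$ satisfying \eqref{weyl} for which
\[
\limsup_{N\to\infty}|S_Nf(g)|=\infty\quad\text{for a.e. }g\in G.
\]
\end{corollary}

\begin{corollary}\label{C2}
On every non-abelian compact connected Lie group of rank at least two, the statement of Theorem \ref{A} is false, even for continuous functions.
\end{corollary}

For question 2), let $\mathcal N=\R^2\times\R^2\times\R^3$ with the product
\begin{gather*}
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+B(x,y')),\\
B(x,y')=(x_1y_1'-x_2y_2',\ x_2y_1'+x_1y_2',\ x_1y_1'+x_2y_2').
\end{gather*}
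This is a two-step Carnot group. Its Lie algebra is generated by the left-invariant fields $\partial_{x_1}$, $\partial_{x_2}$ and
\[
Y_1=\partial_{y_1}+x_1(\partial_{t_3}+\partial_{t_1})+x_2\partial_{t_2},\qquad
Y_2=\partial_{y_2}+x_1\partial_{t_2}+x_2(\partial_{t_3}-\partial_{t_1}).
\]

\begin{theorem}\label{T2}
Let $L=-(\partial_{x_1}^2+\partial_{x_2}^2+Y_1^2+Y_2^2)$. There is a bounded continuous $f\in L^2(\mathcal N)$ such that $\limsup_{R\to\infty}|\one_{[0,R]}(L)f|=\infty$ a.e.\ on $\mathcal N$.
\end{theorem}

The method applies on the flat torus $\T^d=(\R/2\pi\Z)^d$ too, if systems are allowed. Let $A(\xi)$, $\xi\in\R^d$, be a Hermitian $l\times l$ matrix whose entries are homogeneous polynomials of degree $\nu\ge1$, and which is invertible for $\xi\ne0$. We call $\xi^0\neq0$ a \emph{conical point} if $A(\xi^0)$ has a two-dimensional eigenspace $\mathcal V$ with the following property: the traceless parts of the compressions of $\partial_1A(\xi^0),\ldots,\partial_dA(\xi^0)$ to $\mathcal V$ span a real vector space of dimension at least two. For instance, $(0,0,1)$ is a conical point of the positive definite symbol
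\[
|\xi|^2\begin{pmatrix}1&0\\0&1\end{pmatrix}+\xi_3\begin{pmatrix}\xi_1&\xi_2\\ \xi_2&-\xi_1\end{pmatrix},\qquad \xi\in\R^3 .
\]

\begin{theorem}\label{T3}
If $A$ has a conical point, then there is a continuous $f:\T^d\to\C^l$ such that $\limsup_{R\to\infty}|\one_{[-R,R]}(A(-i\nabla))f|=\infty$ a.e.\ on $\T^d$.
\end{theorem}

The guiding idea comes from Karagulyan's paper \cite{Kar} on the rearranged trigonometric system. There a half-plane rotating in the frequency plane orders a sequence of double trigonometric polynomials, Demeter's bound \cite{Dem} makes their partial sums large, and the sequence is then carried to another orthogonal system with control of the frequencies. We cannot choose the order of summation, so we look for a bad planar order inside the given one. A vertex of $P$ on a wall produces a circular cone on the boundary of $\Ad(G)P$. A plane parallel to a generator of this cone cuts the dilates of $\Ad(G)P$ along confocal parabolas, and these take over the role of the rotating lines.

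The planar example of Section \ref{S2} is a polynomial form of the tree construction in \cite{Kar2}, which descends from the Nikishin--Ul'yanov rearrangement of the Haar system. That construction was adapted to parabolic dilations by Guo, Roos, Seeger and Yung \cite{GRSY}. Comparing multipliers on $G$ with multipliers on $\fg$ is also a classical device, see \cite{ST2}.

\begin{remark}
The cubic sums $\max_j|\lambda_j|\le N$ satisfy the hypothesis of Theorem \ref{T1} on $U(n)$ and $Sp(n)$ for $n\ge2$, and on $SO(n)$ for $n\ge4$. So do the triangular sums on $SU(3)$, taken over the weights $a\omega_1+b\omega_2$ with $a+b\le N$, where $\omega_1,\omega_2$ are the fundamental weights.
\end{remark}

\begin{remark}
The sums are often defined by the condition $\lambda+\rho\in NP$, where $\rho$ is the half-sum of the positive roots. A bounded shift of the weights does not affect the proofs.
\end{remark}

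\begin{remark}
We make no claim about $SU(2)$ and $SO(3)$, or about polytopes with no vertex on a wall. The classical problem of spherical sums on $\T^d$ is not touched either, since a scalar symbol has no conical points. Finally, we do not determine the optimal Weyl multiplier in the range between $\sqrt{\log t}$ and $\log^2t$.
\end{remark}

\section{Double trigonometric polynomials ordered by parabolas}\label{S2}

From now on $k$ is a large integer, implicit constants do not depend on $k$, and
\begin{equation}\label{par}
n=2^k,\qquad Q=n^5,\qquad K=2Q^{2k},\qquad M=K^3 .
\end{equation}
Thus $\log M\sim k^2$. Tori carry normalized measure, and $\spec f$ is the set of frequencies of a trigonometric polynomial $f$. Put
\[
q(\xi)=|\xi|-\xi_1,\quad \xi\in\R^2,\qquad\qquad \sigma_m=\frac{m^2+1}{2}.
\]
The curves $q=\sigma_m$ are parabolas with focus at the origin.

\begin{proposition}\label{P}
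There are trigonometric polynomials $f_1,\ldots,f_{n-1}$ on $\T^2$, with $|f_j|\le1$, that have the following properties. Every $\xi\in\spec f_j$ satisfies
\begin{gather}
|\xi|\le K,\qquad 1+|\xi_2|\lesssim n^{-4}\xi_1,\label{p1}\\
q(\xi)\le\sigma_m-\tfrac14\ \text{ if } m\ge j,\qquad q(\xi)\ge\sigma_m+\tfrac14\ \text{ if } 1\le m<j.\label{p2}
\end{gather}
In particular, the spectra are disjoint. Moreover,
\begin{equation}\label{p3}
\Big\|\sum_{j<n}f_j\Big\|_6\lesssim\sqrt k,
\end{equation}
and the set
\begin{equation}\label{p4}
E=\Big\{x\in\T^2:\ \max_{m<n}\Big|\sum_{j\le m}f_j(x)\Big|\ge\frac k8\Big\}
\end{equation}
has measure at least $1/8$.
\end{proposition}

\begin{proof}
Let $u$ be the Fej\'er mean of order $n$ of the indicator of $\{\theta\in\T:\cos\theta>0\}$. Then $0\le u\le1$, and the $L^1$ distance from $u$ to that indicator is $O(k/n)$. Hence
\begin{equation}\label{bg}
\beta:=\int_\T u(\theta)\cos\theta=\frac1\pi+O\Big(\frac kn\Big),\qquad
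\gamma:=\int_\T\big(u^2+(1-u)^2\big)=1-O\Big(\frac kn\Big).
\end{equation}
For $0\le t\le k$ let $\D_t$ be the family of dyadic subintervals of $[0,n)$ of length $2^{k-t}$. If $I\in\D_t$ and $t<k$, we write $I^-$ and $I^+$ for its left and right halves and $j(I)$ for its midpoint. The midpoints run exactly once through $1,\ldots,n-1$. Put
\[
\theta_I(x)=Q^{2t+2}x_1+j(I)Q^{t+1}x_2,\qquad I\in\D_t,\ t<k.
\]
Starting with $a_{[0,n)}=1$, define
\[
a_{I^+}=a_I\,u(\theta_I),\qquad a_{I^-}=a_I\,(1-u(\theta_I)),\qquad f_{j(I)}=a_I\,e^{i\theta_I}.
\]
The polynomials $a_I$ are non-negative, $a_I=a_{I^-}+a_{I^+}$, and $\sum_{I\in\D_t}a_I=1$. Therefore $|f_j|\le1$ and $\sum_j|f_j|=k$.

For $I\in\D_t$ the frequencies of $a_I$ satisfy
\begin{equation}\label{deg}
|\xi_1|\le2nQ^{2t},\qquad|\xi_2|\le2n^2Q^{t}.
\end{equation}
So for $j=j(I)$ and $\xi\in\spec f_j$ we have
\[
\xi_1=Q^{2t+2}\big(1+O(n^{-9})\big),\qquad \xi_2=Q^{t+1}\big(j+O(n^{-3})\big).
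\]
This gives \eqref{p1}. It also gives
\[
q(\xi)=\frac{\xi_2^2}{|\xi|+\xi_1}=\frac{j^2}2+O(n^{-2}),
\]
and \eqref{p2} follows.

The functions $h_t=\sum_{I\in\D_t}f_{j(I)}$, $0\le t<k$, are bounded by $1$. Their frequencies in $x_1$ lie in the lacunary intervals $[Q^{2t+1},Q^{2t+3})$. The Littlewood--Paley inequality in the variable $x_1$ (see \cite[Ch.~XV]{Zyg}) gives
\[
\Big\|\sum_th_t\Big\|_6\lesssim\Big\|\Big(\sum_t|h_t|^2\Big)^{1/2}\Big\|_6\le\sqrt k,
\]
which is \eqref{p3}.

It remains to estimate $|E|$. Write $s_m=\sum_{j\le m}f_j$, with $s_0=0$. A maximum is at least any convex combination, so
\begin{equation}\label{lin}
\max_{m<n}|s_m|\ge\operatorname{Re}\sum_{m=0}^{n-1}a_{[m,m+1)}s_m=\sum_{j=1}^{n-1}b_j\operatorname{Re}f_j,
\qquad b_j=\sum_{m=j}^{n-1}a_{[m,m+1)}.
\end{equation}
If $j=j(I)$ with $I\in\D_t$, then $b_j$ is the sum of $a_{I^+}$ and of the $a_J$ with $J\in\D_t$ lying to the right of $I$. By \eqref{deg}, the frequencies of $a_Ia_J$ satisfy $|\xi_1|<Q^{2t+2}$ for all $I,J\in\D_t$. Consequently, for any trigonometric polynomial $h$ of one variable,
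\begin{equation}\label{fac}
\int_{\T^2}a_Ia_J\,h(\theta_I)=\int_{\T^2}a_Ia_J\cdot\int_\T h .
\end{equation}
Taking $h=\cos$ and $h=u\cos$, we get $\int b_j\operatorname{Re}f_j=\beta\int a_I^2$. Taking $h=u^2+(1-u)^2$ and using induction on $t$, we get $\sum_{I\in\D_t}\int a_I^2=\gamma^t$. Now \eqref{lin} and \eqref{bg} show that
\[
\int_{\T^2}\max_{m<n}|s_m|\ge\beta\sum_{t=0}^{k-1}\gamma^t\ge\frac k4
\]
for large $k$. Since $|s_m|\le k$, the left side is at most $k/8+k|E|$. Thus $|E|\ge1/8$.
\end{proof}

\section{A circular cone in the Lie algebra}

The facts on compact groups used in this section and the next can be found in \cite[Chs.~IV, V]{Kna}. Each $\zeta\in\fg$ is $\Ad$-conjugate to exactly one point $\zeta^+$ of the closed dominant chamber. Define
\[
p(\zeta)=\inf\{R>0:\ \zeta^+\in RP\}.
\]
This function is $\Ad$-invariant and positively homogeneous. On $\ft$ it is the Minkowski functional of $P$, so there it is convex, piecewise linear and Lipschitz. The sum $S_N$ is taken over the weights with $p(\lambda)\le N$.

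\begin{lemma}\label{Lcone}
Let $v$ be a vertex of $P$ lying on a wall. There are $\kappa>0$ and linearly independent $V_1,V_2\in\fg$, not depending on $k$, such that for large $k$
\begin{equation}\label{cone}
p(Mv+\xi_1V_1+\xi_2V_2)=M+\kappa\,q(\xi)\qquad\text{whenever }|\xi|\le K.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be a root orthogonal to $v$, and put $e=\alpha/|\alpha|$. The function $t\mapsto p(v+te)$ is convex and piecewise linear. It is also even, because the reflection in $\alpha$ preserves $P$ and fixes $v$. Hence
\[
p(v+te)=1+\kappa|t|,\qquad|t|\le\varepsilon,
\]
with some $\varepsilon>0$ and $\kappa\ge0$. If $\kappa$ were zero, then $v$ would be the midpoint of a segment contained in $P$. This is impossible for a vertex, so $\kappa>0$.

Let $\fs\cong\mathfrak{su}(2)$ be the subalgebra of $\fg$ attached to $\alpha$. It contains $e$. Since $\langle\alpha,v\rangle=0$, it commutes with $v$ and is orthogonal to $v$. Its connected subgroup therefore fixes $v$, and it acts on the three-dimensional space $\fs$ by all rotations. So for $\eta\in\fs$ the vector $sv+\eta$ is conjugate to $sv+|\eta|e$, and by homogeneity
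\begin{equation}\label{cone2}
p(sv+\eta)=s+\kappa|\eta|\qquad\text{if } s>0,\ |\eta|\le\varepsilon s.
\end{equation}
Choose orthonormal $E_1,E_2\in\fs$ and set $V_1=E_1-\kappa v$, $V_2=E_2$. As $M=K^3$, we may apply \eqref{cone2} with $s=M-\kappa\xi_1$ and $\eta=\xi_1E_1+\xi_2E_2$. This gives \eqref{cone}.
\end{proof}

\section{Plane waves on the group}

Let $X_1,\ldots,X_D$ be an orthonormal basis of $\fg$, acting on functions as left-invariant vector fields, and write $\nabla F=(X_aF)_{a\le D}$. The next lemma is a form of the variance computation known from the theory of coherent states \cite{DF}.

\begin{lemma}\label{Lvar}
For all $F\in C^\infty(G)$ and $\zeta\in\fg$,
\[
\sum_{\lambda\in\Lambda^+}|\lambda-\zeta^+|^2\|F_\lambda\|_2^2\le\sum_{a=1}^D\big\|(X_a-i\langle\zeta,X_a\rangle)F\big\|_2^2 .
\]
\end{lemma}

\begin{proof}
The fields $X_a$ are skew-adjoint and commute with the projections $F\mapsto F_\lambda$. So we may assume $F=F_\lambda$ and $\|F\|_2=1$. The right side then equals
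\[
\sum_a\|X_aF\|_2^2-2\langle-iX_\zeta F,F\rangle+|\zeta|^2,
\]
where $X_\zeta$ is the left-invariant field of $\zeta$. The first sum is the Casimir eigenvalue $\langle\lambda,\lambda+2\rho\rangle$, which is at least $|\lambda|^2$.

Right translations act on the matrix coefficients of $\pi_\lambda$ as a multiple of $\pi_\lambda$. The eigenvalues of $-iX_\zeta$ on this space are therefore the numbers $\langle\mu,\zeta^+\rangle$, where $\mu$ is a weight of $\pi_\lambda$. They do not exceed $\langle\lambda,\zeta^+\rangle$, since $\lambda-\mu$ is a sum of positive roots. Hence the right side is at least $|\lambda|^2-2\langle\lambda,\zeta^+\rangle+|\zeta^+|^2$.
\end{proof}

Let $B_r$ be the open ball of radius $r$ about the origin of $\fg$, with $r$ small. The sets $g\exp B_r$ are the balls of radius $r$ for the bi-invariant metric. Take a maximal disjoint family $g_s\exp B_r$, $s=1,\ldots,J$. The concentric balls of radius $2r$ cover $G$, so $J\sim r^{-D}$. Fix $\chi\in C_0^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. For a function $\varphi$ on $\fg$ define
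\[
U\varphi(g_s\exp Y)=\chi(Y/r)\varphi(Y),\qquad Y\in B_r,\quad 1\le s\le J,
\]
and let $U\varphi=0$ on the rest of $G$. For $\zeta\in\fg$ put $e_\zeta=U(e^{i\langle\zeta,\cdot\rangle})$.

\begin{lemma}\label{Lwave}
We have $|\nabla e_\zeta|\lesssim r^{-1}+|\zeta|$. If $N\ne p(\zeta)$, then
\[
\big\|S_Ne_\zeta-\one_{\{p(\zeta)<N\}}\,e_\zeta\big\|_2\lesssim\frac{r^{-1}+r|\zeta|}{|N-p(\zeta)|}.
\]
\end{lemma}

\begin{proof}
In each chart $Y\mapsto g_s\exp Y$, the field $X_a$ is differentiation in the direction $X_a+O(|Y|)$. Hence
\[
\big|(X_a-i\langle\zeta,X_a\rangle)e_\zeta\big|\lesssim r^{-1}+r|\zeta|
\]
everywhere on $G$, and the first claim follows. Up to sign, the difference in the second claim is the sum of those components $(e_\zeta)_\lambda$ for which exactly one of $p(\lambda)$, $p(\zeta)$ exceeds $N$. For these $\lambda$,
\[
|N-p(\zeta)|\le|p(\lambda)-p(\zeta^+)|\lesssim|\lambda-\zeta^+|.
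\]
It remains to apply Lemma \ref{Lvar}.
\end{proof}

\section{The main lemma}

To reach continuous functions we need to cut off large values. Fix a smooth $\omega:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a scalar or vector-valued function $F$ put
\[
F^\flat=F\cdot\omega\big(k^{-7/8}|F|\big).
\]
Then $|F^\flat|\le\min(|F|,2k^{7/8})$. If $F$ is smooth, then so is $F^\flat$, and $|\nabla F^\flat|\lesssim|\nabla F|$.

\begin{lemma}\label{Lcut}
Let $\Pi_1\le\dots\le\Pi_{n-1}$ be orthogonal projections in an $L^2$ space, and let $F=F_1+\dots+F_{n-1}$ with $F_j\in L^2$. Suppose that $\|F\|_6\lesssim\sqrt k$ and
\begin{equation}\label{app}
\sum_{m<n}\Big\|\Pi_mF-\sum_{j\le m}F_j\Big\|_2\lesssim1.
\end{equation}
Then
\begin{equation}\label{cut}
\Big\|\max_{m<n}\Big|\Pi_mF^\flat-\sum_{j\le m}F_j\Big|\Big\|_2\lesssim k^{3/4}.
\end{equation}
In particular, if $\max_m|\sum_{j\le m}F_j|\gtrsim k$ on a set of measure $\gtrsim1$, then for large $k$ we have $\max_m|\Pi_mF^\flat|\gtrsim k$ on a subset of measure $\gtrsim1$.
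\end{lemma}

\begin{proof}
We have
\[
\|F-F^\flat\|_2^2\le\int_{|F|>k^{7/8}}|F|^2\le k^{-7/2}\|F\|_6^6\lesssim k^{-1/2}.
\]
By Theorem \ref{MR}, $\|\max_m|\Pi_m(F-F^\flat)|\|_2\lesssim k\cdot k^{-1/4}$. Together with \eqref{app} this gives \eqref{cut}. The last assertion follows from Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{Lmain}
Let $P$ have a vertex on a wall. For every large $k$ there is $H_k\in C^\infty(G)$ such that
\begin{equation}\label{m1}
\|H_k\|_\infty\le2k^{7/8},\qquad\|H_k\|_2\lesssim\sqrt k,\qquad\|\nabla H_k\|_2\lesssim M^{12},
\end{equation}
and $\max_{N\le M^{12}}|S_NH_k|\gtrsim k$ on a set of measure $\gtrsim1$.
\end{lemma}

\begin{proof}
Take $v,\kappa,V_1,V_2$ from Lemma \ref{Lcone} and the polynomials $f_j$ from Proposition \ref{P}. Let $\tau=M^{10}$, and use the operator $U$ with $r=\tau^{-1/2}$. Put
\[
\zeta(\xi)=\tau(Mv+\xi_1V_1+\xi_2V_2),\qquad
x(Y)=\big(\tau\langle V_1,Y\rangle,\tau\langle V_2,Y\rangle\big)\bmod2\pi,
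\]
and define
\[
F_j=\sum_{\xi\in\spec f_j}\widehat f_j(\xi)\,e_{\zeta(\xi)},\qquad F=\sum_{j<n}F_j .
\]
In the charts this reads
\begin{equation}\label{chart}
F_j(g_s\exp Y)=\chi(Y/r)\,e^{i\tau M\langle v,Y\rangle}f_j(x(Y)).
\end{equation}

Since $V_1$ and $V_2$ are independent, $\fg$ is tiled by congruent parallelepipeds of diameter $O(1/\tau)$, on each of which $x(Y)$ is uniformly distributed over $\T^2$. Their diameter is much smaller than $r$. So for every measurable $h\ge0$ on $\T^2$, the integrals of $h(x(Y))$ over $B_{r/2}$ and over $B_r$ are both comparable to $r^D\int_{\T^2}h$. In the charts Haar measure is comparable to Lebesgue measure, and $J\sim r^{-D}$. Thus \eqref{chart} and Proposition \ref{P} yield
\begin{equation}\label{dist}
\|F\|_2\le\|F\|_6\lesssim\sqrt k,\qquad
\Big|\Big\{\max_{m<n}\Big|\sum_{j\le m}F_j\Big|\ge\frac k8\Big\}\Big|\gtrsim1.
\end{equation}

Let $N_m$ be the integer part of $\tau(M+\kappa\sigma_m)$, $1\le m<n$. Then $N_m\le M^{12}$. For $\xi\in\spec f_j$, \eqref{cone} gives $p(\zeta(\xi))=\tau(M+\kappa q(\xi))$. By \eqref{p2} this number is smaller than $N_m$ exactly when $j\le m$, and its distance from $N_m$ is $\gtrsim\tau$. Since $|\zeta(\xi)|\lesssim\tau M$, Lemma \ref{Lwave} gives
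\[
\big\|S_{N_m}e_{\zeta(\xi)}-\one_{\{j\le m\}}e_{\zeta(\xi)}\big\|_2\lesssim M\tau^{-1/2}=M^{-4},
\qquad|\nabla e_{\zeta(\xi)}|\lesssim M^{11}.
\]
There are $O(K^2)$, hence $O(M)$, frequencies $\xi$ in all, and $|\widehat f_j(\xi)|\le1$. Therefore
\[
\sum_{m<n}\Big\|S_{N_m}F-\sum_{j\le m}F_j\Big\|_2\lesssim nM^{-3}\le1,\qquad|\nabla F|\lesssim M^{12}.
\]
By \eqref{dist} and Lemma \ref{Lcut} with $\Pi_m=S_{N_m}$, the function $H_k=F^\flat$ has all the required properties.
\end{proof}

\section{Proof of the main theorem and its corollaries}

\begin{proof}[Proof of Theorem \ref{T1}]
Given a large $N$, take the largest $k$ with $M^{12}\le N$. By \eqref{par}, $k\sim\sqrt{\log N}$. For a suitable constant $C$, the function $f=H_k/(C\sqrt k)$ has $\|f\|_2\le1$. By Lemma \ref{Lmain}, $\max_{m\le N}|S_mf|\gtrsim\sqrt k$ on a set of measure $\gtrsim1$.
\end{proof}

The passage to divergence almost everywhere uses random translations and signs, as in Stein's maximal principle \cite{Ste}. We state it in a form that also covers Theorems \ref{T2} and \ref{T3}.

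\begin{lemma}\label{Lcond}
Let $\Gamma$ be a connected unimodular Lie group. Let $\mathcal S$ be a countable family of linear operators on $L^2(\Gamma;\C^l)$ that commute with left translations and map $L^2$ boundedly into the bounded continuous functions. Write $S^*f=\sup_{S\in\mathcal S}|Sf|$. Let $X$ be a Banach space, continuously embedded in $L^2$, on which left translations act isometrically. Suppose that for all large $k$ there is $H_k\in X$ such that $S^*H_k$ is finite everywhere,
\[
\|H_k\|_X=o(k),
\]
and $S^*H_k\gtrsim k$ on a set of measure $\gtrsim1$ contained in a fixed compact set. Then $S^*f=\infty$ a.e.\ for some $f\in X$.
\end{lemma}

\begin{proof}
By passing to a subsequence and rescaling, we obtain functions $h_j$ with $\|h_j\|_X\le2^{-j}$ and $S^*h_j\ge j$ on sets $E_j$. These sets have measure $\gtrsim1$ and lie in a fixed compact set. Choose $g_j\in\Gamma$ independently according to a positive continuous probability density. For fixed $x$, the probabilities of the events $g_j^{-1}x\in E_j$ are bounded away from zero. By the Borel--Cantelli lemma and Fubini's theorem, we can fix the $g_j$ so that a.e.\ $x$ belongs to $g_jE_j$ for infinitely many $j$.

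Let $\varepsilon_j$ be independent random signs and put
\[
f_\varepsilon(x)=\sum_j\varepsilon_jh_j(g_j^{-1}x).
\]
The series converges in $X$. If $x\in g_jE_j$ and $\varepsilon,\varepsilon'$ differ only in the $j$th place, then $S^*f_\varepsilon(x)+S^*f_{\varepsilon'}(x)\ge2j$. Hence $S^*f_\varepsilon(x)\ge j$ with probability at least $1/2$. For a.e.\ $x$ this holds for infinitely many $j$, so $S^*f_\varepsilon(x)=\infty$ with probability at least $1/2$. This is a tail event, because every $S^*h_j$ is finite. Its probability is therefore $1$, and Fubini's theorem provides the required choice of signs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Let $X$ be the space of continuous functions on $G$ for which the norm
\[
\|f\|_X=\|f\|_\infty+\Big(\sum_\lambda w(|\lambda|)\|f_\lambda\|_2^2\Big)^{1/2}
\]
is finite. Take $H_k$ from Lemma \ref{Lmain} and split the sum at $|\lambda|=M^{13}$. Lemma \ref{Lvar} with $\zeta=0$ and \eqref{m1} give
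\[
\sum_\lambda w(|\lambda|)\|(H_k)_\lambda\|_2^2\lesssim k\,w(M^{13})+M^{24}\sup_{t\ge M^{13}}\frac{w(t)}{t^2}.
\]
Here $w(M^{13})=o(\sqrt{\log M})=o(k)$, and the last term tends to zero. Together with $\|H_k\|_\infty\le2k^{7/8}$ this gives $\|H_k\|_X=o(k)$. The Fourier series of the smooth function $H_k$ converges absolutely and uniformly, so its partial sums are bounded. Now apply Lemma \ref{Lcond} with $\mathcal S=\{S_N\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Such a group has a wall, and the wall contains a unit vector $v$. Let $P$ be the convex hull of the Weyl group orbits of $v$ and of $\pm b_1,\pm b_2,\ldots$, where $(b_j)$ is an orthonormal basis of $\ft$. This polytope is admissible. It lies in the unit ball, so $v$ is one of its vertices. Apply Corollary \ref{C1} with $w=1$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

The Fourier transform in $(y,t)$, with dual variables $(\eta,\mu)\in\R^2\times\R^3$, turns $L$ into the family of operators
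\[
L_{\eta,\mu}=-\Delta_x+|\eta+W(\mu)x|^2,\qquad
W(\mu)=\begin{pmatrix}\mu_3+\mu_1&\mu_2\\ \mu_2&\mu_3-\mu_1\end{pmatrix},
\]
on $L^2(\R^2)$. The eigenvalues of $W=W(\mu)$ are $\mu_3\pm|(\mu_1,\mu_2)|$. Suppose that both are positive. Let $\mathbf e$ be a unit eigenvector for the larger one, and put $x^0=-W^{-1}\eta$. Then $L_{\eta,\mu}$ is a harmonic oscillator centered at $x^0$, and
\begin{equation}\label{osc}
\langle\mathbf e,x-x^0\rangle\exp\big(-\tfrac12\langle W(x-x^0),x-x^0\rangle\big)
\end{equation}
is an eigenfunction with eigenvalue $4\mu_3+2|(\mu_1,\mu_2)|$. At the point
\[
\mu(\xi)=(\xi_1,\ \xi_2,\ M-\xi_1/2)
\]
this eigenvalue equals $4M+2q(\xi)$.

Let $Z$ be the set of $\eta\in10\sqrt M\,\Z^2$ with $|\eta|\le M$. Define
\[
\psi(x)=x_1e^{-|x|^2/2},\qquad\psi_\eta(x)=\psi\Big(\sqrt M\,x+\frac{\eta}{\sqrt M}\Big),\qquad
\Phi(x,y)=\sum_{\eta\in Z}e^{i\eta\cdot y}\psi_\eta(x).
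\]
The centers $-\eta/M$ lie in the unit disc and are $10/\sqrt M$-separated, so $|\Phi(x,y)|\lesssim e^{-|x|}$. If the argument of $\psi$ in one of the terms is within $1/10$ of $(1,0)$, then that term dominates and $|\Phi(x,y)|\ge1/3$ for all $y$. Since $\#Z\sim M$, such points $x$ form a set $\Omega\subset\{|x|\le2\}$ of measure $\gtrsim1$.

Fix a function $b(y,t)=\int e^{i(\eta\cdot y+\mu\cdot t)}\phi(\eta,\mu)\,d\eta\,d\mu$, where $\phi\ge0$ is smooth, has integral $1$, and is supported in the ball of radius $1/100$ about the origin. Then $b$ is a Schwartz function and $|b|\ge1/2$ for $|(y,t)|\le50$. Put
\[
F_j(x,y,t)=b(y,t)\,\Phi(x,y)\,e^{iMt_3}f_j(t_1-t_3/2,\ t_2),\qquad F=\sum_{j<n}F_j .
\]
By Proposition \ref{P}, $\|F\|_2+\|F\|_6\lesssim\sqrt k$, and $\max_m|\sum_{j\le m}F_j|\gtrsim k$ on a subset of $\Omega\times\{|(y,t)|\le50\}$ of measure $\gtrsim1$.

The partial Fourier transform of $F$ is supported in disjoint balls of radius $1/100$ about the points $(\eta,\mu(\xi))$, where $\eta\in Z$ and $\xi\in\spec f_j$. On such a ball it is a scalar multiple of $\psi_\eta$. Let $(\eta',\mu')$ be a point of this ball. By \eqref{p1}, the corresponding quantities in \eqref{osc} satisfy
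\[
\frac WM=I+O\Big(\frac KM\Big),\qquad\sqrt M\Big(x^0+\frac\eta M\Big)=O\Big(\frac K{\sqrt M}\Big),\qquad\mathbf e=(1,0)+O(n^{-4}),
\]
for a suitable sign of $\mathbf e$. All three errors are $O(n^{-4})$. Hence $\psi_\eta$ differs by $O(n^{-4}\|\psi_\eta\|_2)$ in $L^2(\R^2)$ from $\sqrt M$ times the eigenfunction \eqref{osc} of $L_{\eta',\mu'}$. Its eigenvalue is within $6/100$ of $4M+2q(\xi)$. By \eqref{p2}, it is at most $R_m=4M+2\sigma_m$ exactly when $j\le m$. Plancherel's theorem now gives
\[
\Big\|\one_{[0,R_m]}(L)F-\sum_{j\le m}F_j\Big\|_2\lesssim n^{-4}\|F\|_2\lesssim n^{-4}\sqrt k,
\]
so \eqref{app} holds with $\Pi_m=\one_{[0,R_m]}(L)$.

By Lemma \ref{Lcut}, the Schwartz function $H_k=F^\flat$ satisfies $\max_m|\Pi_mH_k|\gtrsim k$ on a set of measure $\gtrsim1$ inside a fixed ball. Also $\|H_k\|_\infty+\|H_k\|_2=o(k)$. For a sufficiently large integer $s$ one has the Sobolev inequality $\|h\|_\infty\lesssim\|(1+L)^sh\|_2$, see \cite{Fol}. It shows that each $\one_{[0,R]}(L)$ maps $L^2$ boundedly into the bounded continuous functions, and that the spectral sums of $H_k$ are uniformly bounded. The numbers $R_m$ are integers. We finish by applying Lemma \ref{Lcond} to the operators $\one_{[0,R]}(L)$, $R=1,2,\ldots$, and to the space $X$ of bounded continuous functions in $L^2(\mathcal N)$.\qed

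\section{Proof of Theorem \ref{T3}}

Let $\mu_0$ be the eigenvalue of $A(\xi^0)$ on $\mathcal V$. Replacing $A$ by $-A$ if necessary, we assume $\mu_0>0$. Let $\Pi$ be the orthogonal projection on $\mathcal V$. Denote by $A'(\eta)$ the derivative of $A$ at $\xi^0$ in the direction $\eta$, and by $A_{\mathcal V}'(\eta)$ its compression to $\mathcal V$. Euler's identity gives $A_{\mathcal V}'(\xi^0)=\nu\mu_0I$.

A two-dimensional real space of traceless Hermitian $2\times2$ matrices has a basis $T_1,T_2$ of anticommuting involutions. Scalar parts can be adjusted by adding multiples of $\xi^0$. So there are linearly independent $V_1,V_2\in\R^d$ with
\[
A_{\mathcal V}'(V_1)=T_1-I,\qquad A_{\mathcal V}'(V_2)=T_2 .
\]
The larger eigenvalue of $A_{\mathcal V}'(\xi_1V_1+\xi_2V_2)$ is then $q(\xi)$. Fix a unit vector $\mathbf e_0\in\mathcal V$ with $T_1\mathbf e_0=\mathbf e_0$. For $\xi\in\spec f_j$, \eqref{p1} shows that $q(\xi)$ has a unit eigenvector $\mathbf e=\mathbf e_0+O(n^{-4})$.

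Let $z_0,z_1,z_2\in\Z^d$ be lattice points nearest to $M^2\xi^0$, $MV_1$ and $MV_2$. For large $k$ the vectors $z_1,z_2$ are independent, so the homomorphism $x\mapsto(z_1\cdot x,z_2\cdot x)$ from $\T^d$ onto $\T^2$ preserves measure. Put
\[
F_j(x)=e^{iz_0\cdot x}f_j(z_1\cdot x,\ z_2\cdot x)\,\mathbf e_0,\qquad F=\sum_{j<n}F_j .
\]
Then \eqref{dist} holds. The frequencies of $F_j$ are the distinct points $z(\xi)=z_0+\xi_1z_1+\xi_2z_2$, $\xi\in\spec f_j$, and
\[
M^{-2}z(\xi)=\xi^0+\eta+O(KM^{-2}),\qquad\eta=M^{-1}(\xi_1V_1+\xi_2V_2).
\]
Consider the vector
\[
\mathbf e'=\mathbf e-(A(\xi^0)-\mu_0)^{-1}(I-\Pi)A'(\eta)\mathbf e=\mathbf e+O(K/M),
\]
where the inverse is taken on $\mathcal V^\perp$. Since $\Pi A'(\eta)\mathbf e=M^{-1}q(\xi)\mathbf e$, the first order terms in Taylor's formula cancel, and
\[
\Big(M^{-2\nu}A(z(\xi))-\mu_0-\frac{q(\xi)}M\Big)\mathbf e'=O(K^2M^{-2}).
\]
Put $R_m=M^{2\nu}(\mu_0+\sigma_m/M)$. By \eqref{p2}, the number $\mu_0+q(\xi)/M$ is at distance at least $1/(4M)$ from $\pm M^{-2\nu}R_m$, and it lies between these two points exactly when $j\le m$. The spectral theorem gives
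\[
\big|\one_{[-R_m,R_m]}(A(z(\xi)))\,\mathbf e_0-\one_{\{j\le m\}}\mathbf e_0\big|\lesssim n^{-4}+\frac{K^2}M\lesssim n^{-4}.
\]
By Parseval's identity, \eqref{app} holds with $\Pi_m=\one_{[-R_m,R_m]}(A(-i\nabla))$.

Lemma \ref{Lcut} shows that $H_k=F^\flat$ satisfies $\max_m|\Pi_mH_k|\gtrsim k$ on a set of measure $\gtrsim1$, while $\|H_k\|_\infty=o(k)$. As $H_k$ is smooth, its Fourier coefficients are summable and its spectral sums are uniformly bounded. By ellipticity, each projection $\one_{[-R,R]}(A(-i\nabla))$ has finite rank. We apply Lemma \ref{Lcond} with $X=C(\T^d;\C^l)$ and with $\mathcal S$ consisting of the projections $\Pi_m$ for all $m$ and $k$. This proves the theorem.\qed

\end{document}
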